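\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SN}{\mathbb S_N}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Hel}{\mathrm{Hel}}
\newcommand{\dw}{\mathsf d}
\newcommand{\cs}{\mathsf c}
\newcommand{\sn}{\mathsf s}
\newcommand{\ee}{\mathsf e}
\newcommand{\vs}{v_\star}
\newcommand{\lv}{\langle v\rangle}

\title{Kac's Process with Noncutoff Hard Potentials\\ Mixes at the Time Set by the Boltzmann Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
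We determine how long Kac's $N$-particle gas takes to reach equilibrium, for hard potentials with a moderate angular singularity in dimension three. From the worst initial configuration, the total variation distance to equilibrium falls abruptly from $1$ to $0$ at time $(\log N)/2\lambda$, where $\lambda$ is the spectral gap of the linearised Boltzmann operator. The main step is an entropy production inequality for the particle system, whose constant does not depend on $N$ and approaches $2\lambda$ near equilibrium.
\end{abstract}

\section{Introduction \& Main Results}

Kac's model \cite{kac} describes a spatially homogeneous gas of $N$ indistinguishable particles. Their velocities lie in the sphere
\[
\SN=\Big\{V\in(\R^3)^N:\ \sum_iV_i=0,\ \sum_i|V_i|^2=3N\Big\},
\]
and the state of the gas is the empirical measure $\mu=N^{-1}\sum_i\delta_{V_i}$. Each unordered pair, with velocities $v,\vs$ and $u=v-\vs$, jumps at rate $N^{-1}B(u,\sigma)d\sigma$ to
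\[
v'=\frac{v+\vs}2+\frac{|u|}2\sigma,\qquad \vs'=\frac{v+\vs}2-\frac{|u|}2\sigma,\qquad\sigma\in S^2 .
\]
Writing $V^{ij}$ for the configuration after such a collision of particles $i$ and $j$, the generator is
\begin{equation}\label{eq:gen}
\G\Phi(V)=\frac1N\sum_{i<j}\int_{S^2}\big(\Phi(V^{ij})-\Phi(V)\big)B(V_i-V_j,\sigma)\,d\sigma .
\end{equation}
With $\cos\theta=\sigma\cdot u/|u|$, we assume throughout that, for some $\gamma\in(0,1]$ and $\nu\in(0,1)$,
\begin{equation}\label{eq:kernel}
B(u,\sigma)=|u|^\gamma b(\cos\theta)1_{\theta\le\pi/2},\qquad c\,\theta^{-2-\nu}\le b(\cos\theta)\le C\theta^{-2-\nu}.
\end{equation}
These are the noncutoff hard potentials with a moderate angular singularity. They include all repulsive forces $r^{-s}$ with $s>5$. Up to the units of time and velocity, this is the process studied by Heydecker \cite{hey}.

Kac asked two questions about his model: whether it produces the Boltzmann equation as $N\to\infty$, and how quickly it reaches equilibrium. For the kernels \eqref{eq:kernel}, the first is answered in \cite{hey}. This paper answers the second.

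\paragraph{Distance to Equilibrium.} The process is reversible for the uniform probability measure $\pi_N$ on $\SN$. We write $V(t)$ for the velocities and $\mu_t$ for their empirical measure. Laws of $\mu_t$ correspond to laws on $\SN$ which are \emph{symmetric} under permutations of the particles, and this correspondence preserves total variation distances. Let $F_t$ be the law of $V(t)$, and set
\[
d_N(t)=\sup_{F_0\text{ symmetric}}\|F_t-\pi_N\|_{\rm TV}\in[0,1].
\]
Equivalently, the supremum runs over all deterministic initial empirical measures.

\paragraph{The Linearised Operator.} Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(M)$. With $\Delta\phi=\phi(v')+\phi(\vs')-\phi(v)-\phi(\vs)$, the linearised Boltzmann operator and its Dirichlet form are
\begin{equation}\label{eq:L}
L\phi(v)=\int B\,\Delta\phi\,M(\vs)\,d\sigma d\vs,\qquad
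\mathcal E(\phi)=\frac14\int B\,(\Delta\phi)^2M(v)M(\vs)\,d\sigma d\vs dv .
\end{equation}
We regard $-L$ as the self-adjoint operator of the closed form $\mathcal E$ on $\{\mathcal E<\infty\}$. Its spectral gap, and the associated time, are
\[
\lambda=\inf\big\{\mathcal E(\phi):\ \|\phi\|=1,\ \phi\perp1,v,|v|^2\big\}>0,\qquad t_N=\frac{\log N}{2\lambda}.
\]

\paragraph{Entropy and its Production.} We write $H(\cdot|\cdot)$ for relative entropy and $H(F)=H(F|\pi_N)$, and we identify laws on $\SN$ with their densities relative to $\pi_N$. With $\Psi(x,y)=(x-y)\log(x/y)$, the entropy production is
\[
D(F)=\frac1{2N}\sum_{i<j}\int B(V_i-V_j,\sigma)\,\Psi\big(F(V),F(V^{ij})\big)\,d\sigma\,d\pi_N .
\]

\paragraph{Notation regarding Tails.} We write $\langle\phi,\mu\rangle=\int\phi\,d\mu$, $\Lambda_k(\mu)=\langle|v|^k,\mu\rangle$ and $\lv=(1+|v|^2)^{1/2}$. Fix $1$-Lipschitz functions $\varphi_j$ with $|\varphi_j|\le1/2$ such that $\dw(\mu,\mu')=\sum_{j\ge1}2^{-j}|\langle\varphi_j,\mu-\mu'\rangle|$ metrises weak convergence. For $a,A>0$ and $\delta\in(0,\infty]$, set
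\[
\K(a,A,\delta)=\big\{V\in\SN:\ \langle e^{a|v|^2},\mu\rangle\le A,\ \dw(\mu,M)\le\delta\big\}.
\]
Constants $c,C$ may depend on $B$ and on the fixed parameters of a statement, but never on $N$ or on the law of the particles. We always take $N$ large in terms of these parameters.

\subsection{Main Results}

Our main result is that the process exhibits the \emph{cutoff phenomenon} of Markov chain theory, at a time given by the Boltzmann equation. This use of the word is unrelated to Grad's angular cutoff.

\begin{theorem}[Mixing Time of the Kac Process]\label{thm:mix}
Assume \eqref{eq:kernel}. For every $\epsilon\in(0,1)$ there is $c>0$ such that, as $N\to\infty$,
\[
d_N\big((1-\epsilon)t_N\big)\to1,\qquad d_N\big((1+\epsilon)t_N\big)=O(N^{-c}).
\]
\end{theorem}

No moment, entropy or chaos assumption is placed on the initial data; a single particle may carry almost all the energy. The upper bound follows from a sharp decay estimate for the entropy of the full $N$-particle law.

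\begin{theorem}[Decay of Entropy at Rate $2\lambda$]\label{thm:decay}
For every $\epsilon>0$ there are $c>0$ and $N_0$ such that the following holds for $N\ge N_0$. For every symmetric initial law $F_0$, possibly singular, there is an event $E$, determined by $(\mu_t)_{t\ge0}$, with $\PP(E)\ge1-N^{-c}$ and
\[
H\big(\mathrm{Law}(V(t)\,|\,E)\big)\le N^\epsilon\min\big(H(F_0),N\big)e^{-2\lambda t}+N^{-c},\qquad1\le t\le2t_N .
\]
\end{theorem}

Proposition \ref{prop:lower} shows that the rate $2\lambda$ cannot be improved, at any polynomial size of $H(F_0)$. Theorem \ref{thm:decay} rests in turn on a functional inequality.

\begin{theorem}[Entropy Production Inequality]\label{thm:ent}
Fix $a,A>0$, and consider symmetric probability densities $F$ on $\SN$ such that
\begin{equation}\label{eq:tail}
\int_{\K(a,A,\delta)^c}\langle e^{a|v|^2},\mu\rangle\,F\,d\pi_N\le N^{-30}.
\end{equation}
\begin{enumerate}[label=\roman*).]
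\item For $\delta=\infty$, there are $\kappa>0$ and $N_0$ such that all such $F$, with $N\ge N_0$, satisfy
\begin{equation}\label{eq:ent}
H(F)\le\frac{D(F)}{2\kappa}+N^{-1/30}.
\end{equation}
\item For every $\kappa\in(0,\lambda)$, there are $\delta>0$ and $N_0$ for which the same conclusion holds.
\end{enumerate}
\end{theorem}

We do not determine the width of the transition around $t_N$, nor the mixing time when the particles are distinguished by labels.

\subsection{Plan of the Paper}

\begin{enumerate}[label=\roman*).]
\item Section \ref{sec:prelim} collects elementary facts, and the external results that we use.
\item Section \ref{sec:mom} shows that Gaussian moments appear, with high probability, within time $\epsilon\log N$.
\item Section \ref{sec:reg} shows that two grazing collisions regularise a velocity. This bounds all conditional densities in terms of $D(F)$.
\item Section \ref{sec:ent} proves Theorem \ref{thm:ent}. We reveal the particles one at a time. Given the past, the next two particles are almost independent, and this reduces the theorem to a two-particle inequality, Lemma \ref{lem:pair}.
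\item Section \ref{sec:decay} deduces Theorem \ref{thm:decay}.
\item Section \ref{sec:lower} follows the slowest mode of $L$ up to time $t_N$, and completes the proof of Theorem \ref{thm:mix}.
\item Section \ref{sec:main} contains the deferred proof of Lemma \ref{lem:pair}, and Appendix \ref{app} constructs the process.
\end{enumerate}

\subsection{Literature Review}

\paragraph{1. Relaxation of Kac's Process.} A spectral gap uniform in $N$ was proved for the one-dimensional model by Janvresse \cite{jan}, and for hard spheres in dimension three by Carlen, Carvalho and Loss \cite{ccl}. For chaotic data the $L^2$ norm is exponentially large in $N$, so a gap only gives relaxation in time $O(N)$, and for singular data it gives nothing. Entropy scales better, but in the one-dimensional model the best constant in $D\ge cH$ vanishes as $N\to\infty$ \cite{vil,ein,gwx}. Weaker inequalities hold there under additional assumptions \cite{cce}. Mischler and Mouhot \cite{mm} and Rousset \cite{rou} obtained $N$-uniform relaxation in distances normalised per particle, which do not control the total variation distance of the full law.

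\paragraph{2. Mixing Times.} For Kac's one-dimensional walk, Pillai and Smith \cite{ps} found the order of the mixing time. Jain and Mizgerd \cite{jm} recently proved cutoff from a coordinate vector, at a time governed by the largest remaining coordinate. The collision rates of that walk do not depend on the velocities. For the kernels \eqref{eq:kernel}, we know of no earlier bound on the mixing time with explicit dependence on $N$. The form of $t_N$ resembles the result of Lubetzky and Sly \cite{ls} for the Ising model, where the gap of an infinite-volume dynamics appears.

\paragraph{3. Noncutoff Hard Potentials.} Heydecker \cite{hey} proved propagation of chaos with a logarithmic rate, and Liu, Xu and Zhang \cite{lxz} obtained a polynomial rate on bounded time intervals. The gap $\lambda$ governs the relaxation of the Boltzmann equation itself, by work of Mouhot \cite{mou} with angular cutoff and Tristani \cite{tri} without. Theorem \ref{thm:mix} concerns times of order $\log N$ and deviations of order $N^{-1/2}$, and its proof uses none of these convergence results. The one-particle analogue of \eqref{eq:ent} is Cercignani's conjecture. It fails under polynomial moment bounds \cite{bc}, and is studied under exponential moment bounds in the recent preprint \cite{cerc}. We claim no novelty for the product case of Lemma \ref{lem:pair}i).

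\paragraph{4. Methods.} The decomposition of entropy along the particles is in the spirit of Lu and Yau \cite{ly}. That conditioning makes pairs almost independent is the `pinning' argument of \cite{mon,rt}. The smoothing effect of two collisions is known for the iterated gain operator \cite{abr}. Time-dependent weights were used to create exponential moments in \cite{acgm,fou}. The lower bound follows Wilson's eigenfunction method \cite{wil}. Lemma \ref{lem:lip} uses Tanaka's coupling \cite{tan}, together with the idea of \cite{hey} that a high power weight absorbs the errors of this coupling.

\section{Collisions, Equilibrium and Entropy}\label{sec:prelim}

\paragraph{1. Collisions.} Write $\cs=\cos(\theta/2)$ and $\sn=\sin(\theta/2)$. Then $|v'-v|=\sn|u|$, and
\begin{equation}\label{eq:geom}
\big|\,|v'|^2-\cs^2|v|^2-\sn^2|\vs|^2\big|\le2\cs\sn|v||\vs|.
\end{equation}
The same holds with the two particles exchanged. The map $(v,\vs,\sigma)\mapsto(v',\vs',u/|u|)$ is an involution which preserves $dvd\vs d\sigma$ and $B$.

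To couple the collisions of $(v,\vs)$ and $(\tilde v,\tilde v_\star)$, let $O$ be the rotation of a plane containing $u,\tilde u$ which takes $u/|u|$ to $\tilde u/|\tilde u|$. Use $O\sigma$ for the second pair, so that the angles $\theta$ agree. The matrix $A=|\tilde u|O/|u|$ has $\|A-\mathrm{Id}\|\le|\tilde u-u|/|u|$, and it maps $v'-v$ and $v'-\vs$ to their counterparts. Hence
\begin{equation}\label{eq:couple}
|(\tilde v'-\tilde v)-(v'-v)|\le\sn|\tilde u-u|,\qquad|(\tilde v'-\tilde v_\star)-(v'-\vs)|\le\cs|\tilde u-u| .
\end{equation}
We use the bounded kernels $B_K=\min(|u|^\gamma,K)\,b(\cos\theta)1_{1/K<\theta\le\pi/2}$ as approximations of $B$.

\begin{proposition}\label{prop:wp}
The martingale problem for \eqref{eq:gen}, on Lipschitz functions, is well posed. It defines a Feller process, reversible for $\pi_N$. If $H(F_s)<\infty$ and $t\ge s$, then $H(F_t)+\int_s^tD(F_r)dr\le H(F_s)$.
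\end{proposition}

Well-posedness is proved in \cite{hey}; a short proof of the whole statement is in Appendix \ref{app}. For locally Lipschitz $\phi$, the process $\langle\phi,\mu_t\rangle$ is the sum of a drift and a martingale, whose drift and predictable quadratic variation have rates
\begin{equation}\label{eq:qv}
\frac12\int B\,\Delta\phi\,d\sigma\,d\mu_t\,d\mu_t\qquad\text{and}\qquad\frac1{2N}\int B\,(\Delta\phi)^2d\sigma\,d\mu_t\,d\mu_t .
\end{equation}

\paragraph{2. Equilibrium.} Consider $n\ge3$ velocities with given mean $p$ and temperature $T=(3n)^{-1}\sum|V_i-p|^2$, and let $\omega$ be the direction of $V_{n-1}-V_n$. On its support, the uniform law of these velocities is
\begin{equation}\label{eq:unif}
z_n^{-1}\,T^{-(3n-5)/2}\,|V_{n-1}-V_n|\,dV_1\cdots dV_{n-2}\,d\omega,\qquad z_n\le C^n .
\end{equation}
The one-particle marginal of $\pi_n$ is
\[
M_n(v)=c_n\Big(1-\frac{|v|^2}{3(n-1)}\Big)_+^{(3n-8)/2},\qquad c_n=(2\pi)^{-3/2}\big(1+O(1/n)\big).
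\]
Expanding the logarithm gives, for large $n$,
\begin{equation}\label{eq:Mn}
M_n\le(1+C/n)M,\qquad|\log(M_n/M)|\le C\lv^4/n\quad\text{for }|v|^2\le n .
\end{equation}
The measure $\pi_N$ is $M^{\otimes N}$ conditioned on momentum and energy. For $n\ge3$ Gaussian particles, these two quantities have an explicit joint density, whose maximum and whose value at $(0,3n)$ are both of order $n^{-2}$. Therefore
\begin{equation}\label{eq:marg}
\text{the $(N-n)$-particle marginal of $\pi_N$ is at most }C(N/n)^2M^{\otimes(N-n)} .
\end{equation}
Split the particles into two halves and apply the Hoeffding and Marcinkiewicz--Zygmund inequalities to each. For fixed $\delta\in(0,\infty]$ and $a\le10^{-3}$, this gives
\begin{equation}\label{eq:equil}
\pi_N\big(\dw(\mu,M)>\delta\big)\le Ce^{-cN},\qquad\int_{\K(a,3,\delta)^c}\langle e^{a|v|^2},\mu\rangle\,d\pi_N\le N^{-31}.
\end{equation}

\paragraph{3. Entropy.} Put $\ee(x)=x\log x-x+1$. The Hellinger distance is defined by $\Hel^2(P,P')=\int(\sqrt{dP}-\sqrt{dP'})^2$. It is contracted by Markov kernels, and satisfies
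\begin{equation}\label{eq:hel}
\Hel^2(P,P')\le H(P|P'),\qquad P(\mathcal A)\le2P'(\mathcal A)+2\Hel^2(P,P').
\end{equation}
Let $f$ be the density of two or more velocities, relative to Lebesgue measure or to the uniform measure on a sphere of fixed momentum and energy. Let $f'$ be its value after a collision of the first two. Since $\Psi(x,y)\ge4(\sqrt x-\sqrt y)^2$,
\begin{equation}\label{eq:D2}
D_2(f):=\frac14\int B\,\Psi(f,f')\ \ge\int B\big(\sqrt f-\sqrt{f'}\big)^2 .
\end{equation}
For symmetric $F$ we have $D(F)=(N-1)D_2(F)$. The function $\Psi$ is convex and $1$-homogeneous. So $D_2$ decreases when other particles are integrated out, and its mean is unchanged by conditioning on other particles. By convexity and Fatou's lemma, it is lower semicontinuous for weak $L^1$ convergence.

\paragraph{4. External Results.} Besides textbook facts, we use the following.
\begin{enumerate}[label=(E\arabic*)]
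\item\label{E:grad} (Grad \cite{grad}.) If $0\le\tilde B(|u|,\cos\theta)\le C(1+|u|)$, then the operators taking $\phi$ to $\int\tilde BM(\vs)(\phi(v')+\phi(\vs'))d\sigma d\vs$ and to $\int\tilde BM(\vs)\phi(\vs)d\sigma d\vs$ are compact on $L^2(M)$.
\item\label{E:ccl} (Carlen, Carvalho and Loss \cite[Theorem 1.1]{ccl}.) The Kac process on $\mathbb S_n$ with kernel $|u|^\gamma$, constant on all of $S^2$, has spectral gap bounded below uniformly in $n$.
\item\label{E:ag} (Arcones and Gin\'e \cite[Proposition 2.3]{ag}.) Let $\psi$ be symmetric, with $|\psi|\le1$ and $\int\psi(v,\vs)M(\vs)d\vs=0$ for all $v$. If the $Z_i$ are independent with law $M$, then $\PP(|\sum_{i\ne j\le n}\psi(Z_i,Z_j)|>nt)\le Ce^{-ct}$.
\item\label{E:simon} (Simon \cite{sim}.) If closed nonnegative forms increase to a densely defined form, then the associated operators converge in the strong resolvent sense.
\end{enumerate}
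The form $\mathcal E$ dominates the form of $B_K$, whose collision frequency tends to infinity uniformly in $v$ as $K\to\infty$. By \ref{E:grad} and the min-max principle, $L$ has discrete spectrum. Its kernel is spanned by $1,v,|v|^2$. So $\lambda$ is positive, and $-\lambda$ is an isolated eigenvalue.

A symmetric function is unchanged when $\sigma$ is replaced by $-\sigma$, and $b\ge c$ on $\{\theta\le\pi/2\}$. Hence \ref{E:ccl}, \eqref{eq:D2} and scaling show that a symmetric probability density $g$ of $n$ velocities, on a sphere of temperature $T$, satisfies
\begin{equation}\label{eq:gap}
\int(\sqrt g-1)^2\le2\,\mathrm{Var}(\sqrt g)\le CT^{-\gamma/2}\,n\,D_2(g).
\end{equation}

\section{Moment Estimates for the Kac Process}\label{sec:mom}

\subsection{Polynomial Moments}

The following estimates are standard; compare \cite[Section 4]{hey}.

\begin{lemma}\label{lem:poly}
Let $k\ge4$. For any initial law, $\E\Lambda_k(\mu_t)\le C\min\big(1+t^{-k/\gamma},\,1+\E\Lambda_k(\mu_0)\big)$ and $\PP(\Lambda_k(\mu_2)>C)\le C/N$.
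\end{lemma}

\begin{proof}
By \eqref{eq:geom}, $|v'|\le\cs|v|+\sn|\vs|$. Since $\int\theta b\,d\sigma<\infty$, we obtain
\[
\int b\,\Delta|v|^k\,d\sigma\le-c(|v|^k+|\vs|^k)+C(|v|^{k-1}|\vs|+|v||\vs|^{k-1}).
\]
Using $\big||v|^\gamma-|\vs|^\gamma\big|\le|u|^\gamma\le|v|^\gamma+|\vs|^\gamma$ and $\Lambda_2=3$, it follows that $\G\Lambda_k\le C-c\Lambda_k^{1+\gamma/k}$. Jensen's inequality gives the first claim.

Let $\mathcal M$ be the martingale part of $\Lambda_k(\mu_t)$ on $[1,2]$. By \eqref{eq:qv}, the first claim and Doob's inequality, $\sup|\mathcal M|\le1$ with probability at least $1-C/N$. On this event, $y=\Lambda_k-\mathcal M$ satisfies $\dot y\le C-c(y-1)_+^{1+\gamma/k}$, so that $y(2)\le C$.
\end{proof}

\subsection{Appearance of Gaussian Moments}

\begin{proposition}\label{prop:gauss}
For every $\epsilon>0$ there is $a\in(0,10^{-3}]$ such that, for any initial law,
\[
\PP\Big(\langle e^{a|v|^2},\mu_t\rangle\le2\ \text{ for all }t\in[\epsilon\log N,\log^2N]\Big)\ge1-N^{-1/3}.
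\]
\end{proposition}

We interpolate between polynomial and Gaussian weights. Put
\[
W_p(x)=(1+x/p)^p,\qquad U_p=\langle W_p(a|v|^2)-1,\mu\rangle .
\]
Both increase with $p$. For $p\ge1$, the function $W_p$ is convex and log-concave.

\begin{lemma}\label{lem:drift}
There are $p_0\ge25$ and $\delta_0\in(0,1)$ with the following property. For every $\Gamma>0$, all sufficiently small $a>0$ and all $p\ge p_0$,
\[
\G U_p+2\Gamma\,\partial_pU_p\le-U_p+\delta_0/4\qquad\text{on the set }\{U_{p/2}\le\delta_0\}.
\]
\end{lemma}

\begin{proof}
By symmetry we consider pairs with $|\vs|\le|v|$. Write $x=a|v|^2$ and $y=a|\vs|^2$, let $x',y'$ be their values after the collision, and put $W=W_p$ and $\chi=W'(x)/W(x)=p/(p+x)$.

\emph{Gain.} By \eqref{eq:geom}, $\max(x',y')\le x+\min(y,\theta\sqrt{xy})$. If this maximum is at most $x$, then $\Delta W\le0$ by convexity. Otherwise $\min(x',y')\le y$. In both cases, by convexity,
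\[
\Delta W\le\min\big(1,\theta\sqrt{x/y}\big)\big(W(x+y)-W(x)\big).
\]
Put $z=\chi y\le y$. Since $y\le x$, the ratio $W(x+y)/W(x)=(1+z/p)^p$ is at most $(1+y/(p+y))^p\le W_{p/2}(y)$. It is also at most $e^z$. Treating $z\le1$ and $z>1$ separately, we get
\[
\int b\,(\Delta W)_+d\sigma\le C(\chi x)^{\nu/2}W(x)\frac{(1+z/p)^p-1}{z^{\nu/2}}\le C(\chi x)^{\nu/2}W(x)\big(\sqrt y+W_{p/2}(y)-1\big).
\]

\emph{Loss.} Suppose that $x\ge x_0$ and $|\vs|^2\le6$, and take $a\le1/6$. At least half of the particles are such partners, and $|u|\ge|v|/2$ if $x_0$ is large. Let $\theta\ge C_1(\chi x)^{-1/2}$. For $C_1$ and $x_0$ large, \eqref{eq:geom} gives $\max(x',y')\le x-\theta^2x/10$. By log-concavity,
\[
\Delta W\le\big(2e^{-C_1^2/10}-1\big)W(x)\le-W(x)/2 .
\]
We have $\chi x\ge\frac12\min(p,x)$. So, for $p_0$ and $x_0$ large, these angles have $b$-measure at least $c(\chi x)^{\nu/2}$, and $\chi x\ge1$.

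\emph{Conclusion.} Integrating over both particles,
\[
\G U_p\le\int|v|^\gamma(\chi x)^{\nu/2}W(x)\big[C(\sqrt a+\delta_0)-c1_{x\ge x_0}\big]\mu(dv).
\]
Choose $\delta_0$ and $a$ small, and set $J=\langle|v|^\gamma W(x)1_{x\ge x_0},\mu\rangle$. Since $\gamma+\nu\le2$, we obtain $\G U_p\le-cJ+Ca^{\nu/2}$. On the other hand, $\partial_pW\le W\log(1+x/p)$. Thus $W-1$ and $\partial_pW$ are bounded by $Cx$ for $x\le x_0$, and by $Cx^{\gamma/2}W$ for $x\ge x_0$. Hence $U_p+\partial_pU_p\le Ca+Ca^{\gamma/2}J$, and the claim follows for small $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Let $p_N=(\log N)/100$, $\Gamma=1/(50\epsilon)$, and $p(t)=\min(p_0+\Gamma(t-2),p_N)$ for $t\ge2$. Then $p(t)=p_N$ for $t\ge\epsilon\log N$. By Lemma \ref{lem:poly} we may take $a$ so small that $U_{2p_0}(\mu_2)\le\delta_0/4$, outside an event of probability $C/N$. We condition on such a state at time $2$.

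Let $\tau$ be the first time at which $U_{p(t)}>\delta_0$. Before $\tau$, Lemma \ref{lem:drift} applies with both $p(t)$ and $2p(t)$. The second choice gives $\E[U_{2p(t)}1_{t<\tau}]\le\delta_0$.

Let $\mathcal M$ be the martingale part of $U_{p(t)}$, stopped at $\tau$. For $y\le x$ we have $|\Delta W_p|\le C\theta xW_p(2x)$, and $W_p(2x)^2\le16^pW_{2p}(x)$. Before $\tau$, each particle has $W_{p_0}(x)\le2N$, so $x^{5/2}\le CN^{1/10}$. By \eqref{eq:qv}, the expected quadratic variation of $\mathcal M$ up to time $\log^2N$ is at most
\[
CN^{-1}\,16^{p_N}N^{1/10}\log^2N\le N^{-1/2}.
\]
Hence $\sup|\mathcal M|\le\delta_0/8$ with probability at least $1-CN^{-1/2}$. On this event, $w=U_{p(t)}-\mathcal M$ satisfies $\dot w\le-w+3\delta_0/8$. So $U_{p(t)}\le\delta_0/2$ up to and including time $\tau\wedge\log^2N$, which forces $\tau>\log^2N$.

Finally, $U_{p_N}\le1$ implies $x\le p_N(2N)^{1/p_N}\le Cp_N$ for every particle. In this range, $W_{p_N}(x)\ge e^{x/(1+C)}$. It remains to decrease $a$.
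\end{proof}

\section{Regularisation by Grazing Collisions}\label{sec:reg}

For $\eta\in(0,1/4]$, put $\varrho=\eta^{3/\nu}$ and define a Markov kernel $\Pi^{ij}_\eta$ as follows. If $|V_i-V_j|<\eta$, nothing happens. Otherwise particles $i$ and $j$ collide, with $\sigma$ uniform on the cap $\{|V_i'-V_i|\le\varrho\}$. In that case $V_i'$ is uniform on a subset, of area $\pi\varrho^2$, of the sphere with diameter $[V_i,V_j]$.

This kernel is reversible. On the cap, \eqref{eq:kernel} shows that $B$ is at least $c|u|^{\gamma+\nu}\varrho^{-\nu}\ge c/\eta$ times the density of $\sigma$. By \eqref{eq:D2} and the convexity of $y\mapsto(\sqrt x-\sqrt y)^2$,
\begin{equation}\label{eq:onestep}
\Hel^2(f,f\Pi^{12}_\eta)\le C\eta\,D_2(f).
\end{equation}

\begin{lemma}[Two Collisions]\label{lem:two}
Let $P$ be a law of $n\ge3$ velocities, and put $m_0=1+12/\nu$. Let $S\subset\R^3$ have Lebesgue measure at most $s$; it may depend measurably on $V_4,\dots,V_n$. Then
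\[
P\big(V_1\in S,\ 2\eta\le|V_1-V_j|\le\eta^{-1}\text{ for }j=2,3\big)\le C\eta^{-m_0}s+C\sum_{j=2,3}\Hel^2(P,P\Pi_\eta^{1j}).
\]
\end{lemma}

\begin{proof}
Call the event $\mathcal A$. Let $V'$ be obtained from $V$ by $\Pi^{12}_\eta$, and $V''$ from $V'$ by $\Pi^{13}_\eta$. By \eqref{eq:hel}, the triangle inequality and contraction, it suffices to show that $\PP(V''\in\mathcal A\,|\,V)\le C\eta^{-m_0}s$.

If $V''\in\mathcal A$, then $|V_1'-V_3|\ge2\eta$ and $|V_1-V_2|=|V_1'-V_2'|\in[\eta,2/\eta]$. So both collisions took place. The point $x=V_1'$ has density at most $\varrho^{-2}$ on a fixed sphere of diameter at most $2/\eta$. Write $V_1''=V_3+r\omega$, where $\omega\in S^2$ and $r=(x-V_3)\cdot\omega$. On the second collision sphere, the area element is $|x-V_3|\,r\,d\omega$, and this is at most $2r^2d\omega$ on the cap.

For fixed $\omega$, Archimedes' theorem shows that the image of the area measure of the first sphere under $x\mapsto r$ is at most $C\eta^{-1}dr$. So, on this event, the law of $V_1''$ is at most $C\eta^{-1}\varrho^{-4}r^2\,dr\,d\omega$, which is $C\eta^{-m_0}$ times Lebesgue measure.
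\end{proof}

Let $V$ have a symmetric density $F$ on $\SN$. For $k\le N-2$, let $f_k$ be the conditional Lebesgue density of $V_k$ given $V_1,\dots,V_{k-1}$. Let $f_\circ$ be the conditional density of the direction $\omega$ of $V_{N-1}-V_N$, given $V_1,\dots,V_{N-2}$.

\begin{lemma}\label{lem:crude}
Let $X$ be any of $\log f_k(V_k)$, $\log f_\circ(\omega)$ and $-\log|V_{N-1}-V_N|$. With $D=D(F)$,
\[
\PP(X>\ell)\le CN(1+D)e^{-c\ell},\qquad\ell\ge0 .
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. On $\SN$ we have $N^{-1}\sum_j|V_j-V_1|^2\ge3$. So if $|V_1-V_2|\le s\le1$, then some $j\ge3$ has $|V_1-V_j|\ge1$. By symmetry,
\[
\PP(|V_1-V_2|\le s)\le N\,\PP(|V_1-V_2|\le s,\ |V_1-V_3|\ge1).
\]
After one step of $\Pi^{13}_\eta$, the last event has probability at most $4s^2/\varrho^2$. By \eqref{eq:hel} and \eqref{eq:onestep}, with $\eta=s^{\nu/6}$, we obtain $\PP(|V_1-V_2|\le s)\le CN(1+D)s^{\nu/6}$. This is the claim for the third variable. Together with Chebyshev's inequality, it gives
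\begin{equation}\label{eq:degen}
\PP\big(|V_i-V_j|\notin[2\eta,\eta^{-1}]\big)\le CN(1+D)\eta^{\nu/6}.
\end{equation}
For the first variable, apply Lemma \ref{lem:two} to the particles $k,k+1,k+2$, with $S=\{f_k>e^\ell\}$, $s=e^{-\ell}$ and $\eta=e^{-\ell/2m_0}$. Then use \eqref{eq:onestep} and \eqref{eq:degen}.

For the second, note that on $\{\eta\le|V_{N-1}-V_N|\le\eta^{-1}\}$ one step of $\Pi_\eta^{N-1,N}$ gives $\omega$ a density at most $(\eta\varrho)^{-2}\le\eta^{-m_0}$. We conclude in the same way.
\end{proof}

Let $g_n$ be the conditional density of the last $n$ velocities given the others, relative to the uniform law. Their temperature is at most $N$. So \eqref{eq:unif} gives
\begin{equation}\label{eq:block}
\log g_n\le X_1+\dots+X_n+Cn\log N,
\end{equation}
where each $X_j$ is one of the variables of Lemma \ref{lem:crude}.

\begin{cor}\label{cor:reg}
For every symmetric initial law, $H(F_1)\le CN\log N$.
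\end{cor}

\begin{proof}
Lemma \ref{lem:crude} and \eqref{eq:block}, with $n=N$, give $H(F)\le C_2N\log(N+D(F))$. Suppose first that $H(F_0)<\infty$. While $H(F_t)\ge C_2N\log2N$, we have $D(F_t)\ge\frac12e^{H(F_t)/C_2N}$. By Proposition \ref{prop:wp}, $e^{-H(F_t)/C_2N}$ then increases at rate at least $1/(2C_2N)$. This gives a bound independent of $H(F_0)$. The general case follows by weak approximation of $F_0$, using the Feller property and the lower semicontinuity of $H$.
\end{proof}

\section{Proof of Theorem \ref{thm:ent}}\label{sec:ent}

The key estimate is the following. Its proof is deferred to Section \ref{sec:main}.

\begin{lemma}[Two-Particle Inequality]\label{lem:pair}
Fix $a,A,\epsilon>0$. Consider symmetric probability densities $f^{(2)}$ on $\R^3\times\R^3$ whose marginal $f$ has mean $0$ and satisfies $\int|v|^2f=3$ and $\int e^{a|v|^2}f\le A$. Put $I=\Hel^2(f^{(2)},f\otimes f)$.
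\begin{enumerate}[label=\roman*).]
\item There are $\kappa>0$ and $\Theta_0$ such that, for all such $f^{(2)}$ and all $\Theta\ge\Theta_0$,
\begin{equation}\label{eq:pair}
H(f|M)\le\frac{D_2(f^{(2)})}{2\kappa}+\frac1\Theta+\Theta^\epsilon\Big(I+\int f\log_+\frac f\Theta\Big).
\end{equation}
\item For every $\kappa\in(0,\lambda)$, there are $\delta>0$ and $\Theta_0$ such that \eqref{eq:pair} holds whenever $\Theta\ge\Theta_0$ and $\dw(f,M)\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
We may assume that $D=D(F)<\infty$. Put
\[
n_0=\lceil N^{1/4}\rceil,\qquad m=N-n_0,\qquad\mathcal R=N^{-1/3}D+N^{-1/20}.
\]
Errors of size $N^{1/100}\mathcal R$ will be acceptable.

\paragraph{1. The Chain Rule.} Let $k\le m+1$ and $n=N-k+1$. Let $\mu^{(k)},p_k,T_k$ be the empirical measure, mean and temperature of $V_k,\dots,V_N$. By the conservation laws, $p_k$ and $T_k$ are functions of the \emph{past} $V_1,\dots,V_{k-1}$. By symmetry, $f_k=\E[\mu^{(k)}|\text{past}]$. So $f_k$ has mean $p_k$ and temperature $T_k$.

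Let $f_k^{(2)}$ be the conditional density of $(V_k,V_{k+1})$. A hat denotes the change of variables $v\mapsto(v-p_k)/\sqrt{T_k}$. The chain rule for entropy reads
\begin{equation}\label{eq:chain}
H(F)=\sum_{k\le m}\E H(\hat f_k|M_{N-k+1})+H_{\rm last},\qquad H_{\rm last}=\E\log g_{n_0}.
\end{equation}

\paragraph{2. Exceptional Events.} By Lemma \ref{lem:crude}, we can fix $C_3\ge2$ so that each of its variables satisfies
\begin{equation}\label{eq:excess}
\E(X-C_3\log N)_+\le N^{-20}(1+D).
\end{equation}
We have
\[
\frac{|V_{N-1}-V_N|^2}{6N}\le T_k\le N,\qquad1-\frac{|\hat V_k|^2}{3(n-1)}=\frac{(n-1)T_{k+1}}{nT_k}.
\]
Let $Y$ be any of $\log\hat f_k(\hat V_k)$, $-\log M_n(\hat V_k)$ and $-\log T_k$. Then $Y\le CN(\log N+X_+)$ for one of the variables $X$. Consequently,
\begin{equation}\label{eq:bad}
\E[Y_+1_{\mathcal B}]\le N^{-8}(1+D)\qquad\text{whenever }\PP(\mathcal B)\le N^{-10}.
\end{equation}

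\paragraph{3. Typical Conditional Laws.} Let $\mathcal A_k$ be the event that $V\in\K(a,A,\delta)$ and
\[
\langle e^{a|v|^2/16},\mu^{(k)}\rangle\le A+1,\qquad|p_k|+|T_k-1|\le N^{-1/20},\qquad\dw(\mu^{(k)},\mu)\le\delta .
\]
Given $\mu$, the last $n\ge N^{1/4}$ velocities are a uniform sample without replacement. On $\K(a,A,\delta)$, every particle has $e^{a|V_i|^2/16}\le(AN)^{1/16}$ and $|V_i|^2\le C\log N$. By Hoeffding's inequality for such samples, $\PP(\{V\in\K(a,A,\delta)\}\setminus\mathcal A_k)\le\exp(-N^{1/10})$. Together with \eqref{eq:tail}, this gives
\[
\E Z_k\le N^{-28},\qquad Z_k=\langle e^{a|v|^2/16},\mu^{(k)}\rangle1_{\mathcal A_k^c}.
\]
Let $\Omega_k=\{\E[Z_k|\text{past}]\le1/N\}$, so that $\PP(\Omega_k^c)\le N^{-27}$. On $\Omega_k$ we have $\PP(\mathcal A_k^c|\text{past})\le1/N$, and therefore
\begin{equation}\label{eq:typical}
|p_k|+|T_k-1|\le N^{-1/20},\qquad\int e^{a|v|^2/64}\hat f_k\le2(A+2),\qquad\dw(\hat f_k,M)\le3\delta .
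\end{equation}

\paragraph{4. The Last Block.} For $\ell\ge1$ we have $\ee(x)\le C\ell(\sqrt x-1)^2+x(\log x-\ell)_+$. Apply this to $x=g_{n_0}$, with $\ell=Cn_0\log N$. We control the second term by \eqref{eq:block} and \eqref{eq:excess}. For the first, we use \eqref{eq:gap} on $\Omega_{m+1}$ and the trivial bound $2$ elsewhere. Since $\E D_2(g_{n_0})=D/(N-1)$,
\begin{equation}\label{eq:last}
H_{\rm last}\le Cn_0\log N\Big(\frac{n_0D}N+N^{-27}\Big)+n_0N^{-20}(1+D)\le\mathcal R .
\end{equation}

\paragraph{5. Almost Independence.} Let $s_k=-\E\log f_k(V_k)$, which is finite by Lemma \ref{lem:crude}. By symmetry, the conditional mutual information of $V_k$ and $V_{k+1}$ given the past equals $s_k-s_{k+1}$. So $I_k=\Hel^2(f_k^{(2)},f_k\otimes f_k)$ satisfies $\E I_k\le s_k-s_{k+1}$. The Gaussian maximises entropy at fixed variance, so $s_1\le-\int M\log M$. Telescoping,
\[
\sum_{k\le m}\E I_k\le-\int M\log M-s_{m+1}=\E H(\hat f_{m+1}|M)-\frac32\E\log T_{m+1}.
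\]
By \eqref{eq:Mn} and the chain rule for the last block,
\[
\E H(\hat f_{m+1}|M)\le\E H(\hat f_{m+1}|M_{n_0})+C/n_0\le H_{\rm last}+C/n_0 .
\]
Using \eqref{eq:bad} and \eqref{eq:typical} for the temperature term, we conclude that
\begin{equation}\label{eq:info}
\sum_{k\le m}\E I_k\le C\mathcal R .
\end{equation}

\paragraph{6. Conclusion.} We first replace $M_n$ by $M$ in \eqref{eq:chain}. Put $R=\log N$ and fix $\epsilon'>0$. By \eqref{eq:Mn} and Pinsker's inequality,
\begin{align*}
\int_{|v|\le R}\hat f_k\log\frac M{M_n}&\le\frac{CR^4}n\|\hat f_k-M_n\|_{L^1}+\int_{|v|\le R}(M-M_n)\\
&\le\epsilon'H(\hat f_k|M)+\frac{C_{\epsilon'}R^8}{n^2}.
\end{align*}
By \eqref{eq:typical}, the event $\Omega_k^c\cup\{|\hat V_k|>R\}$ has probability at most $N^{-10}$, so \eqref{eq:bad} controls its contribution. Summing over $k$, and using \eqref{eq:last}, we get
\begin{equation}\label{eq:reduced}
H(F)\le(1+\epsilon')\sum_{k\le m}\E\big[1_{\Omega_k}H(\hat f_k|M)\big]+C_{\epsilon'}\mathcal R .
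\end{equation}

On $\Omega_k$, apply Lemma \ref{lem:pair} to $\hat f_k^{(2)}$, with the moment bound \eqref{eq:typical}. Take $\Theta=2N^{C_3}$, and $\epsilon$ so small that $\Theta^\epsilon\le N^{1/100}$. In case i), let $\kappa'$ be the constant given by the lemma, and put $\kappa=\kappa'/2$. In case ii), pick $\kappa'\in(\kappa,\lambda)$, and let $3\delta$ be the radius given by the lemma for $\kappa'$.

We have $D_2(\hat f_k^{(2)})=T_k^{-\gamma/2}D_2(f_k^{(2)})$ and $\E D_2(f_k^{(2)})\le D/(N-1)$. The error terms in \eqref{eq:pair} are controlled by \eqref{eq:info} and \eqref{eq:excess}. Thus \eqref{eq:reduced} becomes
\[
H(F)\le\frac{1+\epsilon'+o(1)}{2\kappa'}D+C_{\epsilon'}N^{1/100}\mathcal R .
\]
For $\epsilon'$ small and $N$ large, this implies \eqref{eq:ent}.
\end{proof}

\section{Proof of Theorem \ref{thm:decay}}\label{sec:decay}

The law of the process need not satisfy \eqref{eq:tail}. We therefore discard the paths which leave a good set.

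\begin{lemma}\label{lem:kill}
Let $a\le10^{-3}$, and suppose that the conclusion of Theorem \ref{thm:ent} holds with parameters $a$, $A=3$, $\delta$ and $\kappa$. Let $F_0$ be symmetric and $s_0\in[1,2t_N]$. Put
\[
E=\{V(t)\in\K(a,2,\delta/2)\text{ for all }t\in[s_0,2t_N]\},\qquad p=\PP(E^c).
\]
If $p\le1/2$, then for $1\le t\le2t_N$,
\[
H\big(\mathrm{Law}(V(t)|E)\big)\le C\big(H(F_1)e^{-2\kappa(t-s_0)_+}+p+N^{-1/30}\big).
\]
\end{lemma}

\begin{proof}
The set $\K(a,2,\delta/2)$ is compact, and lies in the interior of $\K(a,3,\delta)$. By the Feller property, there is $\tau>0$, depending on $N$, with the following property. From any point of the first set, and at any time $s\le\tau$, the process lies outside the second set with probability at most $e^{-N^2}$.

At the times $s_0+j\tau$, $j\ge0$, kill the process if it lies outside $\K(a,2,\delta/2)$. Let $\tilde F_t$ be the sub-probability density of the surviving paths. Define
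\[
Z_t=1+\int\tilde F_t\,d\pi_N,\qquad G_t=\frac{1+\tilde F_t}{Z_t},\qquad\mathcal F_t=\int(1+\tilde F_t)\log(1+\tilde F_t)\,d\pi_N-2\log2 .
\]
Then $\mathcal F_t=Z_tH(G_t)+Z_t\log Z_t-2\log2\le Z_tH(G_t)$. For $1\le t\le s_0$, convexity gives $\mathcal F_t\le H(F_t)\le H(F_1)$.

For $t\ge s_0$, the density $G_t$ satisfies \eqref{eq:tail}. This follows from \eqref{eq:equil}, the choice of $\tau$, and the bound $\langle e^{a|v|^2},\mu\rangle\le e^{3aN}$. Hence $Z_tD(G_t)\ge2\kappa(\mathcal F_t-2N^{-1/30})$. Between killing times, $Z_t$ is constant and $G_t$ is the law of a Kac process, so Proposition \ref{prop:wp} applies. At killing times $\mathcal F_t$ can only decrease, because $(1+x)\log(1+x)$ is increasing. Gr\"onwall's lemma yields
\[
\mathcal F_t\le H(F_1)e^{-2\kappa(t-s_0)_+}+2N^{-1/30}.
\]

Let $\bar F_t\le\tilde F_t$ be the density of $\PP(V(t)\in\cdot\,,E)$. Using the elementary bound $\ee(x)\le C\ee((1+x)/2)$,
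\[
(1-p)H\Big(\frac{\bar F_t}{1-p}\Big)\le\int\ee(\bar F_t)\,d\pi_N\le C\int\ee\Big(\frac{1+\bar F_t}2\Big)d\pi_N\le C(\mathcal F_t+2p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Fix a small $\epsilon'>0$, and put $s=\epsilon'\log N$. Take $a$ from Proposition \ref{prop:gauss}, applied with $\epsilon'$. Take $\delta$ from Theorem \ref{thm:ent}ii), applied with $a$, $A=3$ and $\kappa=\lambda-\epsilon'$.

We first show that the gas comes close to $M$ and stays there. Apply Lemma \ref{lem:kill} with $s_0=s$, no constraint on $\dw$, and the constant of Theorem \ref{thm:ent}i). The corresponding event $E_1$ has probability at least $1-N^{-1/3}$. By Corollary \ref{cor:reg}, there is $c>0$ such that
\[
H\big(\mathrm{Law}(V(t)|E_1)\big)\le N^{1-c},\qquad2s\le t\le2t_N .
\]
Any law $P$ satisfies $P(\mathcal A)\log(1/\pi_N(\mathcal A))\le H(P)+\log2$. So \eqref{eq:equil} gives $\PP(\dw(\mu_t,M)>\delta/4\,|\,E_1)\le CN^{-c}$ at each such time.

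By \eqref{eq:qv}, each $\langle\varphi_j,\mu_t\rangle$ has bounded drift. Its quadratic variation has rate at most $C\Lambda_{2+\gamma}/N\le CN^{-1/2}$. Apply Doob's inequality to finitely many $\varphi_j$. Outside an event of probability $N^{-1/3}$, the measure $\mu_t$ then moves by at most $\delta/4$ in the metric $\dw$ on each interval of a fixed, sufficiently fine grid in $[2s,2t_N]$. A union bound over the $O(\log N)$ grid times shows that, with a smaller $c>0$,
\[
\PP\big(V(t)\in\K(a,2,\delta/2)\text{ for all }t\in[2s,2t_N]\big)\ge1-N^{-c}.
\]

Let $E$ be this event, and apply Lemma \ref{lem:kill} again, with $s_0=2s$ and $\kappa=\lambda-\epsilon'$. We have $H(F_1)\le C\min(H(F_0),N)\log N$. For $t\le2t_N$, we also have $e^{-2\kappa(t-2s)_+}\le N^{C\epsilon'}e^{-2\lambda t}$, where $C$ depends only on $\lambda$. It remains to choose $\epsilon'$ small and to decrease $c$.
\end{proof}

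\section{Proof of Theorem \ref{thm:mix}}\label{sec:lower}

For the upper bound, apply Theorem \ref{thm:decay} with $\epsilon/2$, at $t=(1+\epsilon)t_N$. The conditional entropy is at most $N^{-\epsilon/2}+N^{-c}$, and $\PP(E^c)\le N^{-c}$. Pinsker's inequality gives the claim.

The lower bound follows from the next proposition, on taking its parameters $\beta$ and $\epsilon$ small.

\begin{proposition}\label{prop:lower}
Let $\beta\in(0,1/2)$ and $\epsilon\in(0,1-2\beta)$. There are symmetric initial laws with $H(F_0)\le CN^{1-2\beta}$ such that $\|F_{t_*}-\pi_N\|_{\rm TV}\to1$, where $t_*=(1-2\beta-\epsilon)t_N$.
\end{proposition}

We will use a linear statistic built from an approximate eigenfunction of $L$. Lemma \ref{lem:lip} gives the pointwise bounds needed for this function. Lemma \ref{lem:transfer} bounds the errors in its evolution in terms of entropy.

\subsection{Two Auxiliary Estimates}

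For $l\ge2$, let $\X$ be the space of locally Lipschitz functions with finite norm
\[
\|\phi\|_\X=|\phi(0)|+[\phi],\qquad[\phi]=\operatorname*{ess\,sup}_v\,\lv^{-l}|\nabla\phi(v)| .
\]
With $w=(1+|v|^2+|\vs|^2)^{1/2}$, we have
\begin{equation}\label{eq:Dphi}
|\Delta\phi|\le2\sn|u|\,w^l\,[\phi].
\end{equation}

\begin{lemma}\label{lem:lip}
For $l$ large enough, $\|e^{tL}\phi\|_\X\le Ce^{Ct}\|\phi\|_\X$. Moreover, $\X$ lies in the domain of $L$, and $L$ acts on $\X$ by the formula \eqref{eq:L}.
\end{lemma}

\begin{proof}
Since $\int b\,d\sigma=\infty$ and $\int\theta b\,d\sigma<\infty$, we can fix $l$ such that
\begin{equation}\label{eq:choosel}
\int_{1/K<\theta\le\pi/2}b\,(\cs^l-1+3\sn)\,d\sigma\le0\qquad\text{for all large }K .
\end{equation}
Let $L_K$ be the operator with kernel $B_K$. We differentiate $L_K\phi$ in $v$, using the coupling \eqref{eq:couple} with $\vs$ fixed. The velocities $v'$ and $\vs'$ move with speed at most $1$ and $\sn$ respectively. The derivative of the rate is at most $B_K/|u|$, and it multiplies \eqref{eq:Dphi}. So $L_K$ is bounded on $\X$ and, for $s$ smaller than the inverse of the total rate,
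\[
|\nabla(\phi+sL_K\phi)(v)|\le[\phi]\Big(\lv^l+s\int B_K\big(\langle v'\rangle^l-\lv^l+3\sn w^l\big)M(\vs)\,d\sigma d\vs\Big).
\]
By \eqref{eq:geom} and Minkowski's inequality, $\langle v'\rangle\le\cs\lv+\sn\langle\vs\rangle$. Hence
\[
\langle v'\rangle^l-\lv^l+3\sn w^l\le(\cs^l-1+3\sn)\lv^l+C\theta\lv^{l-1}\langle\vs\rangle^l .
\]
By \eqref{eq:choosel} and $\gamma\le1$, we get $[\phi+sL_K\phi]\le(1+Cs)[\phi]$, with $C$ independent of $K$. Thus $[e^{tL_K}\phi]\le e^{Ct}[\phi]$.

By \ref{E:simon}, $e^{tL_K}\phi\to e^{tL}\phi$ in $L^2(M)$, and the bound passes to the limit. To control the value at $0$, use $|\phi(0)|\le C(\|\phi\|+[\phi])$ and the contractivity of $e^{tL}$. Finally, by \eqref{eq:Dphi}, $L_K\phi$ converges in $L^2(M)$ to the integral in \eqref{eq:L}. With \ref{E:simon}, this proves the last claim.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $V$ have law $F$ on $\SN$, and put $e=(H(F)+\log N)/N$. Let $\rho$ be bounded with $\langle\rho,M\rangle=0$. Let $\psi$ be bounded and symmetric, with $\int\psi(v,\vs)M(\vs)d\vs=0$ for all $v$. Then
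\[
\E|\langle\rho,\mu\rangle|\le C\big(\|\rho\|\sqrt e+\|\rho\|_\infty e\big),\qquad\E|\langle\psi,\mu\otimes\mu\rangle|\le C\|\psi\|_\infty e .
\]
\end{lemma}

\begin{proof}
Removing three particles changes these quantities by $O(\|\rho\|_\infty/N)$ and $O(\|\psi\|_\infty/N)$. By \eqref{eq:marg}, the law of the other $n=N-3$ particles has entropy at most $CNe$ relative to $M^{\otimes n}$. Under $M^{\otimes n}$ we have
\[
\E\exp\Big(s\Big|\sum_i\rho(V_i)\Big|\Big)\le2e^{Cns^2\|\rho\|^2}\qquad\text{for }0<s\le1/\|\rho\|_\infty .
\]
By \ref{E:ag}, we also have $\E\exp\big(c|\sum_{i,j}\psi(V_i,V_j)|/(n\|\psi\|_\infty)\big)\le C$. Apply the inequality $\E_PY\le H(P|P')+\log\E_{P'}\exp Y$, and optimise over $s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

Put $\alpha=N^{-\beta}$ and $\zeta=\min(\beta,\epsilon)/10$. The signal that we will detect has size
\[
\Sigma=\alpha e^{-\lambda t_*}=N^{-1/2+\epsilon/2}.
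\]

\paragraph{1. An Approximate Eigenfunction.} Choose $h\in C_c^\infty$, orthogonal to $1,v,|v|^2$, whose projection $h_\lambda$ on the eigenspace of $-\lambda$ is nonzero. Put
\[
\phi=e^{\lambda\tau}e^{\tau L}h,\qquad\rho=(L+\lambda)\phi,\qquad\tau=c_1\log N .
\]
Both $\phi$ and $\rho$ have mean zero under $M$. We use Lemma \ref{lem:lip}, the spectral theorem and the fact that $-\lambda$ is isolated. For $c_1$ small, there is $\zeta_1\in(0,\zeta]$ such that
\[
\|\phi\|_\X\le N^\zeta,\qquad\|\rho\|\le N^{-\zeta_1},\qquad(\phi,h)\ge\|h_\lambda\|^2>0 .
\]

\paragraph{2. The Initial Data.} Let $Z_1,\dots,Z_N$ be independent with density $(1+\alpha h)M$. Translate and rescale them to obtain $V(0)\in\SN$. This map sends $M^{\otimes N}$ to $\pi_N$, so $H(F_0)\le N\alpha^2\|h\|^2$.

The empirical temperature of the $Z_i$ is below $1/2$ with exponentially small probability. So each $\E\Lambda_k(\mu_0)$ is bounded, and Lemma \ref{lem:poly} bounds $\E\Lambda_k(\mu_t)$ uniformly in $t$ and $N$.

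The $Z_i$ have mean $0$ and temperature $1$, so the normalisation moves each of them by $O_\PP(N^{-1/2})\langle Z_i\rangle$. Hence
\begin{equation}\label{eq:init}
\langle\phi,\mu_0\rangle=\alpha(\phi,h)+O_\PP(N^{-1/2+\zeta}).
\end{equation}
The same argument with $\alpha=0$ shows that, under $\pi_N$, we have $\langle\phi,\mu\rangle=O_\PP(N^{-1/2+\zeta})=o_\PP(\Sigma)$.

\paragraph{3. Evolution of the Signal.} Put $\psi(v,\vs)=\int B\Delta\phi\,d\sigma-L\phi(v)-L\phi(\vs)$. This kernel is symmetric, and has mean zero under $M$ in each variable. By \eqref{eq:qv},
\begin{equation}\label{eq:duhamel}
\langle\phi,\mu_{t_*}\rangle=e^{-\lambda t_*}\langle\phi,\mu_0\rangle+\int_0^{t_*}e^{-\lambda(t_*-s)}\big(Y_s\,ds+d\mathcal M_s\big),\qquad Y_s=\langle\rho,\mu_s\rangle+\tfrac12\langle\psi,\mu_s\otimes\mu_s\rangle,
\end{equation}
where $\mathcal M$ is a martingale. By \eqref{eq:qv}, \eqref{eq:Dphi} and the moment bounds, its contribution is $O_\PP(N^{-1/2+\zeta})$.

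Apply Theorem \ref{thm:decay} with exponent $\zeta_1/2$, and let $E$ be the resulting event. For $s\le1$, use instead $H(F_s)\le H(F_0)$. Since $\alpha^2e^{-2\lambda t_*}=N^{-1+\epsilon}$, the parameter $e$ of Lemma \ref{lem:transfer} is at most
\[
e(s)=N^{\zeta_1}\alpha^2e^{-2\lambda s},\qquad0\le s\le t_*,
\]
for the law of $V(s)$ given $E$ when $s\ge1$, and for $F_s$ when $s\le1$.

By \eqref{eq:Dphi}, $|\rho|\le CN^\zeta\lv^{l+2}$ and $|\psi|\le CN^\zeta(\lv\langle\vs\rangle)^{l+2}$. Truncate both functions to velocities below $R$, where $R^{2l+4}=N^\zeta$, and centre them again under $M$. The new functions are bounded by $CN^{2\zeta}$, and the $L^2(M)$ norm of $\rho$ does not increase. By the moment bounds and the Gaussian tails of $M$, this changes $Y_s$ by at most $N^{-10}$ in $L^1(\PP)$. So Lemma \ref{lem:transfer} gives
\[
\E\big[|Y_s|1_E\big]\le C\big(N^{-\zeta_1}\sqrt{e(s)}+N^{2\zeta}e(s)\big).
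\]
Consequently,
\[
\E\Big[1_E\int_0^{t_*}e^{-\lambda(t_*-s)}|Y_s|\,ds\Big]\le C\Sigma\big(N^{-\zeta_1/2}\log N+N^{3\zeta-\beta}\big)=o(\Sigma).
\]
By \eqref{eq:init} and \eqref{eq:duhamel}, $\langle\phi,\mu_{t_*}\rangle=\Sigma\,(\phi,h)+o_\PP(\Sigma)$. The event $\{\langle\phi,\mu\rangle\ge\frac12\Sigma\|h_\lambda\|^2\}$ therefore has probability tending to $1$ under $F_{t_*}$, and to $0$ under $\pi_N$. This proves Proposition \ref{prop:lower}, and with it Theorem \ref{thm:mix}.\qed

\section{Main Calculations on the Two-Particle Inequality}\label{sec:main}

We prove both parts of Lemma \ref{lem:pair} by contradiction. If either part fails, there is a sequence of densities violating \eqref{eq:pair}, with $\Theta\to\infty$. We omit the index of the sequence, and pass to subsequences freely. Write $H=H(f|M)$ and $D=D_2(f^{(2)})$.

The right side of \eqref{eq:pair} is finite along the sequence, and hence so is $H$. Moreover, for a fixed $\kappa<\lambda$,
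\begin{equation}\label{eq:contra}
D\le2\kappa H,\qquad\Theta^{-2}+\Theta^{\epsilon/2}I+\int f\log_+(f/\Theta)=o(H).
\end{equation}
In case i) we have in addition $D=o(H)$, and in case ii) we have $\dw(f,M)\to0$. We will show that $\liminf D/H\ge2\lambda$, which contradicts \eqref{eq:contra}. Put
\[
q=\sqrt{f/M},\qquad r=q-1,\qquad q_2=\sqrt{f^{(2)}/(M\otimes M)}.
\]
Then $\|r\|^2\le H$ and $\|q_2-q\otimes q\|^2=I$. For a set $S$, we write $f(S)=\int_Sf$.

\paragraph{1. Large Values of $f$.} The fourth moment of $f$ is bounded and its variance is $3$. So $f$ gives mass at most $1-c$ to any ball of radius $1/2$: use the Paley--Zygmund inequality for centres with $|v|\le3$, and Chebyshev's inequality for the others.

Let $\ell$ be large, $\eta=e^{-\ell/2m_0}$ and $S_\ell=\{f>e^\ell,\ |v|^2\le\ell\}$. For $v\in S_\ell$, the set $\{\vs:2\eta\le|v-\vs|\le\eta^{-1}\}$ then has $f$-mass at least $c$. By \eqref{eq:onestep} and the triangle inequality,
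\[
\Hel^2\big(f\otimes f,(f\otimes f)\Pi_\eta^{12}\big)\le C(\eta D+I).
\]
Apply Lemma \ref{lem:two} to $P=f^{\otimes3}$. As $S_\ell$ has Lebesgue measure at most $e^{-\ell}f(S_\ell)$, we get
\[
c^2f(S_\ell)\le Ce^{-\ell/2}f(S_\ell)+C(\eta D+I).
\]
For large $\ell$, the first term on the right is absorbed on the left. Integrate over $\ell\in[\ell_0,\log\Theta]$, and use \eqref{eq:contra} for the higher levels. For each large fixed $\ell_0$, this gives
\begin{equation}\label{eq:fine}
\int f\,J\le Ce^{-\ell_0/2m_0}H+o(H),\qquad J:=\big(\log f-\max(\ell_0,|v|^2)\big)_+ ,
\end{equation}
where $C$ does not depend on $\ell_0$. We also have the pointwise bound
\begin{equation}\label{eq:logq}
\log q^2\le J+\ell_0+C+\tfrac32|v|^2 .
\end{equation}
Integrating this against $f$, with $\ell_0$ large, shows that $H$ is bounded. Hence $D$ is bounded and $I\to0$.

\paragraph{2. Weak Convergence.} In case ii), $f\to M$ weakly by assumption. In case i), we now know that $D\to0$. Since $H$ is bounded, $f$ converges weakly in $L^1$ to a density $f_\infty$, with mean $0$ and temperature $1$. Also $f^{(2)}\to f_\infty\otimes f_\infty$ weakly in $L^1$. By lower semicontinuity, $D_2(f_\infty\otimes f_\infty)=0$. The equality case of the $H$-theorem gives $f_\infty=M$.

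\paragraph{3. Strong Compactness.} Let $\mathsf P:L^2(M\otimes M)\to L^2(M)$ integrate out $\vs$. For small $\vartheta>0$, let $\Pi$ be the self-adjoint operator on $L^2(M\otimes M)$ which averages over a collision with $\sigma$ uniform on $\{|\cos\theta|\ge\cos\vartheta\}$. Then $\Pi^2$ averages over a collision with a bounded, even angular density. So $(\mathsf P\Pi)(\mathsf P\Pi)^*=\mathsf P\Pi^2\mathsf P^*$ is compact by \ref{E:grad}, and hence $\mathsf P\Pi$ is compact.

Since $q_2$ is symmetric, \eqref{eq:kernel} and \eqref{eq:D2} give the first of the following bounds. The second, for the operator norm, follows from the Cauchy--Schwarz inequality:
\[
\|1_{|u|>\eta}(1-\Pi)q_2\|^2\le C\eta^{-\gamma}\vartheta^\nu D,\qquad\|\mathsf P1_{|u|\le\eta}\|\le C\eta^{3/2}.
\]
Put $\psi=q\otimes q-1$ and $\bar q=(q,1)=1-\frac12\|r\|^2$. Then $\|\psi\|\le2\|r\|$ and $\mathsf P\psi=\bar q\,r-(1-\bar q)$. Therefore
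\[
\big\|\bar q\,r-(1-\bar q)-\mathsf P\Pi\psi\big\|\le C\eta^{3/2}\|r\|+C\eta^{-\gamma/2}\vartheta^{\nu/2}\sqrt D+2\sqrt I .
\]
By Jensen's inequality, $\bar q\ge e^{-H/2}\ge c$. Divide by $\bar q\sqrt H$, and choose first $\eta$ and then $\vartheta$ small. This shows that $r/\sqrt H$ eventually lies within any prescribed distance of a compact set. So we may assume that
\begin{equation}\label{eq:limit}
2r/\sqrt H\to\phi\quad\text{in }L^2(M).
\end{equation}
As $H$ is bounded, $r$ also converges along a subsequence. Then $f$ converges in $L^1$, and Step 2 shows that $\|r\|\to0$.

Let $S=\{f>2M\}$. On $S$ we have $q^2\le Cr^2$, and $M(S)\to0$. By \eqref{eq:limit},
\begin{equation}\label{eq:fS}
f(S)=o(H).
\end{equation}

\paragraph{4. Large Velocities.} We claim that
\begin{equation}\label{eq:claim}
\int_Sf\log q^2=o(H).
\end{equation}
On $S$, the bound \eqref{eq:logq} remains true with $\min(\log q^2,|v|^2)$ in place of $|v|^2$. By \eqref{eq:fine} and \eqref{eq:fS}, it is therefore enough to show that $\int_Sf\min(\log q^2,|v|^2)=o(H)$.

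Fix a large $R$. The region $|v|\le R$ contributes at most $R^2f(S)=o(H)$. The region $|v|^2>(4/a)\log\Theta$ contributes at most $C\Theta^{-2}=o(H)$, by the Gaussian moment. On the rest of $S$, put
\[
\xi(v)=\kappa_0\min(\log q^2,|v|^2),\qquad\kappa_0=\min\Big(1,\frac a{16},\frac{a\epsilon}8\Big),
\]
and put $\xi=0$ elsewhere. On its support, $\xi\ge0$ and $e^\xi\le\min(q^2,e^{\kappa_0|v|^2},\Theta^{\epsilon/2})$.

Young's inequality gives $x\xi\le\Psi(x,y)+y(e^\xi-1)$ for $x,y\ge0$. Apply it with $x=f^{(2)}(v,\vs)$ and $y=f^{(2)}(v',\vs')$, and integrate with respect to $dvd\vs d\sigma$ over
\[
\mathcal O=\{|v|>R,\ |\vs|\le3,\ \pi/4\le\theta\le\pi/2\}.
\]
On this set, $B\ge cR^\gamma$. Using $x\le2y+2(\sqrt x-\sqrt y)^2$, we may replace $f^{(2)}$ by $f\otimes f$ on both sides. The cost is a constant factor and an error $C\Theta^{\epsilon/2}I=o(H)$. Since $f(|\vs|\le3)\ge2/3$, we find
\[
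c\int f\xi\le CR^{-\gamma}D+C\int_{\mathcal O}f(v')f(\vs')\big(e^{\xi(v)}-1\big)+o(H).
\]

We split the last integral into two parts.
\begin{itemize}
\item Where $v',\vs'\notin S$, we have $f(v')f(\vs')\le4M(v)M(\vs)$. Also $e^\xi-1\le q^21_S$. So this part is at most $Cf(S)$.
\item On $\mathcal O$, \eqref{eq:geom} gives $|v'|,|\vs'|\ge|v|/4$. Where $v'\in S$, we bound $e^{\xi(v)}\le e^{a|\vs'|^2}$ and change variables to $(v',\vs',u/|u|)$. This part is at most $CAf(S)$. The same holds where $\vs'\in S$.
\end{itemize}
By \eqref{eq:fS} and \eqref{eq:contra}, $\int f\xi\le CR^{-\gamma}H+o(H)$, with $C$ independent of $R$. Letting $R\to\infty$ proves \eqref{eq:claim}.

\paragraph{5. Linearisation.} We have $H=\int\ee(q^2)M$. Off $S$, $\ee(q^2)=2r^2(1+O(|r|))$, and on $S$, $0\le\ee(q^2)\le q^2\log q^2$. By \eqref{eq:limit}, $r^2/H$ is uniformly integrable, and $r\to0$ in measure. With \eqref{eq:claim}, this gives $H=2\|r\|^2+o(H)$. Hence $H\to0$ and $\|\phi\|^2=2$.

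Let $\chi$ be one of $1,v_1,v_2,v_3,|v|^2$. The normalisation of $f$ gives $2(r,\chi)=-\int\chi r^2M$. Two applications of the Cauchy--Schwarz inequality, with the moment bound, give $|\int\chi r^2M|\le C\|r\|^{3/2}=o(\sqrt H)$. So $\phi\perp1,v,|v|^2$.

Finally, $I=o(H)$ and $\|r\otimes r\|\le H$. Therefore
\[
\frac{q_2-1}{\sqrt H}\to\frac{\phi(v)+\phi(\vs)}2\qquad\text{in }L^2(M\otimes M).
\]
By \eqref{eq:D2} and Fatou's lemma, along a subsequence converging almost everywhere,
\[
\liminf\frac DH\ge\frac14\int B\,(\Delta\phi)^2M(v)M(\vs)\,d\sigma d\vs dv=\mathcal E(\phi)\ge\lambda\|\phi\|^2=2\lambda .
\]
This contradicts \eqref{eq:contra}, and proves Lemma \ref{lem:pair}.\qed

\appendix
\section{Appendix: Proof of Proposition \ref{prop:wp}}\label{app}

Here $N$ is fixed. Let $\G_K$ and $P^K_t$ be the generator and semigroup with kernel $B_K$, where $K$ exceeds the maximum of $|u|^\gamma$ on $\SN$. Couple the collisions of two configurations as in \eqref{eq:couple}, at the smaller of the two rates. A joint collision multiplies their distance by at most $1+C\theta$. The unmatched collisions have rate $\big||u|^\gamma-|\tilde u|^\gamma\big|\,b$ and size at most $C\theta\max(|u|,|\tilde u|)$. The product of these two quantities is at most $C_N|u-\tilde u|\,\theta b$. Since $\int\theta b\,d\sigma<\infty$,
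\[
\mathrm{Lip}(P^K_t\Phi)\le e^{C_Nt}\mathrm{Lip}(\Phi),\qquad\|(\G-\G_K)\Phi\|_\infty\le C_NK^{\nu-1}\mathrm{Lip}(\Phi).
\]
By Duhamel's formula, $P_t^K\Phi$ converges uniformly, locally in $t$. The limit is a Feller semigroup, symmetric in $L^2(\pi_N)$, whose process solves the martingale problem. Testing any other solution against $s\mapsto P^K_{t-s}\Phi$, and letting $K\to\infty$, gives uniqueness.

For the kernel $B_K$ and an initial density bounded above and below, the entropy inequality is an identity, obtained by differentiation. The entropy, and the entropy production for each fixed $B_{K'}$ with $K'\le K$, are lower semicontinuous for weak $L^1$ convergence. So we may let $K\to\infty$, and then $K'\to\infty$. Truncating the initial density from above and below, and using lower semicontinuity again, gives the inequality for all data of finite entropy. The Markov property gives it from any time $s$.\qed

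\end{document}
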